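# Onset of Chiral Order in Frustrated Spin-$S$ $XXZ$ Chains: The Exact $1/S$ Shift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground states of the easy-plane spin-$S$ chain with competing antiferromagnetic couplings near the classical Lifshitz point $j=J_2/J_1=1/4$. For $j=1/4+\lambda/S$ we prove that $S$ times the long-distance chiral correlation tends to $8\max(\lambda-\lambda_c,0)$ as $S\to\infty$, with the thermodynamic limit taken first. The constant $\lambda_c$ is positive, is given explicitly for every anisotropy $0\le\Delta<1$, and equals $\sqrt6/16$ for the $XY$ chain. Chiral long-range order is thereby established for all large integer and half-odd-integer $S$ when $\lambda>\lambda_c$. Its onset is displaced by an amount of order $1/S$, whereas the existing large-$S$ field theory gives $1/S^2$.

## I. Introduction

Competing exchange couplings wind a classical spin chain into a helix. In the quantum chain, the handedness of the helix can stay ordered after its phase has been disordered. The standard model for this effect is

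$$
H=\sum_{\rho=1}^2J_\rho\sum_l\left(S^x_lS^x_{l+\rho}+S^y_lS^y_{l+\rho}+\Delta S^z_lS^z_{l+\rho}\right).\tag{1}
$$

We take an open chain of $L$ sites with $J_1=1$, $J_2=j$ and $0\le\Delta<1$. Classically, the helix appears for $j>1/4$. Its handedness is measured by $\kappa_l=S^x_lS^y_{l+1}-S^y_lS^x_{l+1}$, and $(\kappa_l/S^2)^2\simeq8(j-1/4)$ near the threshold.

Bosonization predicts chiral order at large $j$ [1,2]. Hikihara, Kaburagi and Kawamura located the chiral phases numerically for $S\le2$ and argued that their boundary approaches $j=1/4$ as $S$ grows [3]. They also found that the spin-fluid phase overshoots $j=1/4$, and conjectured that its boundary eventually turns back. Later numerical work treated $S=1/2$ in detail [4].

The approach to the classical limit has been studied by mapping the chain to a two-dimensional helimagnet [5,6]. Kolezhuk's analysis places the chiral transitions at

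$$
j-\tfrac14\simeq\frac{3+5\Delta}{4\pi^2S^2},\tag{2}
$$

with a further factor of about $0.94$ for the onset of chirality at integer $S$ [5]. A different heuristic is to minimize the spin-wave zero-point energy over the pitch, as has been done for Heisenberg chains [7,8]. Neither method controls correlations at infinite distance.

Rigorous results are scarce. The classical domain wall near $j=1/4$ is understood [9]. The large-spin method of Ref. [10] needs reflection positivity and a positive temperature. The quantum Peierls argument of Ref. [11] needs a macroscopic energy barrier, which a chain lacks. We know of no published proof of chiral order in model (1).

Our aim is to prove this order and to determine how it sets in. The threshold we obtain is the one suggested by the zero-point-energy heuristic. We show that it governs the exact ground state at arbitrarily large distances.

Section II states the theorem and introduces the variables. Section III gives the proof. Section IV compares the result with earlier work, and Sec. V is a summary.

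## II. Correlation Function and Method

From now on $x,y,z$ label sites, and bond $x$ joins sites $x$ and $x+1$. Define

$$
C_\kappa(x,y)=S^{-4}\langle\kappa_x\kappa_y\rangle,
$$

$$
K(k)=\sqrt{\Delta(1+\cos k)^2+\tfrac32(1-\Delta)},\qquad
\lambda_c=\frac18\int_{-\pi}^{\pi}\frac{dk}{2\pi}(1+2\cos k)K(k).\tag{3}
$$

Since $K$ is positive and nondecreasing in $\cos k$, we have $\lambda_c>0$.

**Theorem.** *Fix $0\le\Delta<1$ and $\lambda\in\mathbb R$, and put $j=1/4+\lambda/S$. Then*

$$
\lim_{S\to\infty}\ \limsup_{L\to\infty}\ \sup\ \bigl|S\,C_\kappa(x,y)-8\max(\lambda-\lambda_c,0)\bigr|=0 .
$$

*The supremum is over all ground states and all $x,y$ with $|x-y|\ge S$ that lie at least $L^{3/4}$ from both ends. The convergence is uniform for $\lambda$ in compact subsets of $(\lambda_c,\infty)$ or of $(-\infty,\lambda_c]$.*

The difficulty is that a domain wall in this regime has energy of order $\sqrt S$, while the zero-point energy is of order $S$ per site. Cutting the chain to remove a wall therefore costs more than it gains. We instead exchange part of the state gradually for a Gaussian state. This bounds the wall energy from below at one length scale, and an induction carries the bound to all scales.

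**Bond variables.** Rotate every other spin by $\pi$ about the $z$ axis. This reverses the planar nearest-neighbor coupling and leaves $C_\kappa$ unchanged. Write $n_x=S^z_x=h_x-h_{x-1}$, and let

$$
\mathcal H=\bigotimes_{x=0}^L\ell^2(\mathbb Z+xS)
$$

be the space of heights $h_x$. The spin chain is the subspace with $h_0=0$ and $|n_x|\le S$.

Extend the spin operators by zero to $|n_x|>S$. This does not lower the ground energy $E_0$. Such sites are conserved vacancies, and filling a vacancy with a maximally mixed spin leaves the energy unchanged.

Write $h_x=-i\partial/\partial\phi_x$ with $|\phi_x|<\pi$, and put $U_x=e^{i\phi_x}$ and $\sigma=S+1/2$. In Villain's representation [12], $S^+_xS^-_y$ for $x<y$ is the Weyl quantization of

$$
\bigl[(\sigma^2-n_x^2)_+(\sigma^2-n_y^2)_+\bigr]^{1/2}e^{i(\phi_x+\dots+\phi_{y-1})}.\tag{4}
$$

Each term of $H$ is invariant under a common integer shift of the heights and under the flip $(h,\phi)\to(-h,-\phi)$. The scaled fields are

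$$
w_x=\sqrt\sigma\,\phi_x,\qquad p_x=h_x/\sqrt\sigma,\qquad\nu_x=p_x-p_{x-1}.
$$

**Conventions.** Constants $C,c$ do not depend on $S$, $L$ or position. *Negligible* means $O(S^{-N})$ for every $N$, and $o(1)$ refers to $S\to\infty$, both uniformly in $L$. All intervals considered lie at least $S/2$ from the ends of the chain. We use the parameters

$$
m=2\lceil S^{1/42}\rceil,\qquad\xi=m\lceil\sqrt S/m\rceil,\qquad g=\lceil S^{1/200}\rceil,\qquad\ell=g\xi .
$$

For large $S$ they satisfy $g^3\log S\le m\le CS^{1/42}$.

## III. Results

### A. Bounds on low-energy states

Fix a window $W$ of about $S^{3/5}$ bonds. The intervals used with this window lie in its middle half.

A unit vector in $\mathcal H$, possibly tensored with an auxiliary space, is called *tame* if it has two properties:

- It is supported in $|\phi_x|\le2$ for $x\in W$.
- Every product of $N$ fields $w_x,\nu_x$ from $W$ maps it to a vector of norm at most $C_NS^{5N/12}$.

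Suppose $\Psi'$ is obtained from a tame vector by applying a polynomial of bounded degree in the fields, with coefficients bounded by a power of $S$. Let $Z$ be $w_x$ or $\nu_x$. Splitting the spectrum of $Z$ at $|Z|=S^{3/7}$, and using $3/7>5/12$, gives

$$
\|Z\Psi'\|\le S^{3/7}\|\Psi'\|+\text{negligible}.\tag{5}
$$

**Lemma 1.** *Let $\psi$ be a unit vector of the spin chain in the spectral subspace $H-E_0\le S$. Multiply it by $\prod_{x\in W}\chi(\phi_x)$ and normalize, where $\chi$ is smooth, equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. The resulting vector $\Psi$ is tame and differs negligibly from $\psi$ in norm and in energy.*

*Proof.* Let $T_x$ be the planar part of the spin. Apart from a constant, terms at the ends of the chain, and terms of norm $O(S)$ per site, $H$ is the sum of

$$
q_x=\tfrac18|T_{x-1}-2T_x+T_{x+1}|^2+\tfrac\Delta8(n_{x-1}+2n_x+n_{x+1})^2+\tfrac34(1-\Delta)n_x^2\ge0 .
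$$

Put $X_x=|T_{x+1}-T_x|^2+n_x^2+n_{x+1}^2$. Classical spins of length $S$ satisfy

$$
T_x\cdot(T_{x-1}-2T_x+T_{x+1})\le n_x^2-\tfrac12|T_{x+1}-T_x|^2 .
$$

For a fixed local polynomial in the spins divided by $S$, both coherent-state symbols differ from the classical polynomial by $O(1/S)$ [13]. Hence

$$
X_x^2\le CS^2(q_x+q_{x+1}+S).\tag{6}
$$

Take any state of energy $E_0+E$. Replace the spins within $S^{2/3}$ of $x$ by parallel coherent states in the plane. The new terms cost $O(S^2)$ in total, and the energy cannot fall below $E_0$. So the removed $\langle q_y\rangle$ sum to at most $E+CS^2$.

There are therefore sites $y<x-3$ and $y'>x+3$ in this region near which $\langle q\rangle\le C(E+S^2)S^{-2/3}$. By (6), $\langle X\rangle\le C(E+S^{5/3})$ near these sites.

Now start again from the original state and measure spins $y$ and $y'$ in the coherent-state basis. Rotate the spins beyond $y'$ about the $z$ axis so that the two measured azimuths agree. Replace spins $y,\dots,y'$ by planar coherent states along that azimuth.

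On average, the new terms at the left junction cost at most $C\langle X_{y-2}+X_{y-1}+S\rangle$, and similarly on the right. The other new terms cost $O(S)$ each. Thus $\langle q_x\rangle\le C(E+S^{5/3})$. Together with (6), this gives the operator inequality

$$
X_x\le CS^{1/6}(H-E_0+S^{5/3}).\tag{7}
$$

Call a vector *low* if it lies in a spectral subspace $H-E_0\le CS^{5/3}$. If $Z$ is a local polynomial in the spins divided by $S$, its $N$-fold commutator with $H$ is $O(S^N)$. For spectral projections $\Pi,\Pi'$ onto half-lines separated by $S^{5/3}$, it follows that

$$
\|\Pi'Z\Pi\|\le S^{-5N/3}\|\mathrm{ad}_H^NZ\|
$$

is negligible (compare Ref. [14]). So $Z$ maps low vectors to low vectors, with a larger $C$ and a negligible error.

By (7), $(n_x/S)^N$ is then $O(S^{-N/12})$ on low vectors. Expanding the inverse of the square root in (4) shows that $U_x^{\pm1}$ agrees on low vectors with a spin polynomial, to any order in $1/S$. Hence $U_x^{\pm1}$ also preserves low vectors.

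The operator $Z=S_x^+S_{x+1}^--S^2$ satisfies $Z^\dagger Z,\,ZZ^\dagger\le CS^2(X_x+S)$. So $U_x^{\pm1}-1$ is $O(S^{-1/12})$ on low vectors. Consequently, every product of $N$ factors $n_x/S$ and $U_x^{\pm1}-1$ is $O(S^{-N/12})$ on $\psi$.

Finally, $|\phi_x|\le\frac\pi2|U_x-1|$, while $1-\chi$ and all derivatives of $\chi$ vanish near zero. This proves tameness and the norm estimate. The energy estimate follows because only terms of $H$ that meet $W$ fail to commute with the cutoff. ∎

### B. Effective potential

Expanding (4) gives, in the bulk, $H=\text{const}+\sigma H_2+\sum_xP_x+\cdots$. Here

$$
H_2=\tfrac18\sum_x\left[(w_{x+1}-w_x)^2+4\nu_x(K^2\nu)_x\right],
$$

and $P_x$ has the Weyl symbol

$$
\begin{aligned}
P_x={}&-Q(w_x;\nu_x,\nu_{x+1})+\tfrac14Q(w_x+w_{x+1};\nu_x,\nu_{x+2})\\
&-\tfrac\lambda2\left[(w_x+w_{x+1})^2+\nu_x^2+\nu_{x+2}^2\right]+\lambda\Delta\nu_x\nu_{x+2},\\
Q(u;\nu,\nu')={}&\tfrac1{24}u^4+\tfrac14u^2(\nu^2+\nu'^2)-\tfrac18(\nu^2-\nu'^2)^2 .
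\end{aligned}
$$

The omitted terms have degree 2 or 4 with coefficients $O(1/S)$, or even degree $N\ge6$ with coefficients $O(S^{2-N/2})$.

We regard $K$ as the circulant matrix on $W$ with eigenvalues $K(k)$. Because $\Delta<1$, the entries of $K$ and $K^{-1}$ decay exponentially. The identification of the two ends of $W$ thus has a negligible effect in its middle. Define

$$
b_x=w_x+2i(Kp)_x,\qquad B_x=b_{x+1}-b_x .
$$

Then $[b_x,b_y]=0$ and $[b_x,b_y^\dagger]=4K_{xy}$. Up to a constant and boundary terms, $H_2=\frac18\sum_xB_x^\dagger B_x$.

Let $G_u$ be the Gaussian state with $b_xG_u=uG_u$ for all $x$. In its Wigner function, $w$ has mean $u$ and covariance $K$ and is independent of $p$. Write $K_0=K_{xx}$ and $K_1=K_{x,x+1}$.

In $\langle P_x\rangle_{G_u}$, the terms $u^2\langle\nu^2\rangle$ cancel. The remaining $u$-dependent terms are

$$
\left(-\tfrac1{24}+\tfrac16\right)u^4+\left[-\tfrac14K_0+\tfrac12(K_0+K_1)-2\lambda\right]u^2 .
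$$

By (3), up to a constant and a negligible error, this equals

$$
V(u)=\tfrac18u^4-2(\lambda-\lambda_c)u^2+\tfrac18w_*^4\ge0,\qquad w_*^2=8\max(\lambda-\lambda_c,0).\tag{8}
$$

For a tame vector $\Psi$ and an interval $I$, define

$$
\bar w_x=\frac1m\sum_{x\le y<x+m}w_y,\qquad
\mathcal E(I)=\sum_{x\in I}\left[\frac\sigma8\|B_x\Psi\|^2+\langle V(\bar w_x)\rangle\right].
$$

Let $I^+$ be $I$ enlarged by $3m$ bonds on each side, and put

$$
F_x=1+\langle V(\bar w_x)\rangle+\mathcal E(\{x\}^+)/m .
$$

Suppose a real vector $v$ is supported in $I$ and has zero sum. Then $D=v\cdot b$ is a combination of the $B_z$ with coefficients at most $\|v\|_1$, and $[D,D^\dagger]\le C\|v\|_2^2$. Since $v\cdot w=(D+D^\dagger)/2$,

$$
\|(v\cdot w)\Psi\|^2\le C\|v\|_2^2+C\|v\|_1^2\,|I|\,\mathcal E(I)/S .\tag{9}
$$

Applying this argument to $K^{-1}v$ gives the same bound for $v\cdot p$, with $I^+$ in place of $I$ and a negligible error.

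**Lemma 2.** *For a tame vector $\Psi$:*

*(a) Every product of two fields $w_y,\nu_y$ with $|y-x|\le3$ maps $\Psi$ to a vector of norm at most $CF_x^{1/2}$.*

*(b) $\langle P_x\rangle=\mathrm{const}+\langle V(\bar w_x)\rangle+O(F_x/m)$, with a constant independent of $\Psi$.*

*(c) The omitted terms of the expansion at $x$ contribute $O(F_x/m)$.*

*Proof.* Each of $w_y-\bar w_x$ and $\nu_y$ has the form $D+D^\dagger$, where $D$ is a combination of the $B_z$ and

$$
\|D\Psi\|\le Cm(F_x/S)^{1/2}.\tag{10}
$$

Let $Z$ denote $\bar w_x$ or any of these $D,D^\dagger$. It is a combination of the fields whose coefficients have absolute sum at most $Cm$. By (5),

$$
\|ZD\Psi\|\le Cm^2S^{-1/14}F_x^{1/2}\le CF_x^{1/2}/m .\tag{11}
$$

Commutators among the $Z$'s are bounded numbers. In particular, $\|D^\dagger\Psi'\|\le\|D\Psi'\|+C\|\Psi'\|$. Together with $\langle\bar w_x^4\rangle\le CF_x$, these facts give $\|Z_1Z_2\Psi\|\le CF_x^{1/2}$, which proves (a).

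For (b), put $P_x$ in normal order with respect to the $b$'s and substitute the decompositions above. The terms with no $D$ or $D^\dagger$ sum to $\mathrm{const}+{:}V(\bar w_x){:}$. The variance of $\bar w_x$ in $G_u$ is $O(1/m)$, so

$$
{:}V(\bar w_x){:}\;=V(\bar w_x)+O\bigl((1+\bar w_x^2)/m\bigr).
$$

Every other term has a $D$ at its right end or a $D^\dagger$ at its left end, multiplying a polynomial of degree at most three in the $Z$'s. Its expectation is $O(F_x/m)$ by (11) and the bound on $\|Z_1Z_2\Psi\|$.

For (c), part (a) and (5) bound a term of degree $N\ge6$ by $C_NS^{-(N-4)/14}F_x$. The terms of degree 2 and 4 are $O(F_x/S)$. By tameness, the Taylor remainder of a sufficiently high fixed order is $O(1/S)$. ∎

**Lemma 3.** *Let $\lambda>\lambda_c$, and let $I$ consist of at most $3g$ consecutive blocks of $\xi$ bonds. Let $s=\pm1$ be the sign of the average of $w$ over any one of these blocks. For tame $\Psi$ and $x\in I$,*

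$$
\|(\bar w_x-sw_*)\Psi\|^2\le C\,\mathcal E(I^+)/\sqrt S+Cg/m .
$$

*Proof.* Let $u_i$ be the average of $w$ over block $I_i$. For $x\in I_i$, (9) gives

$$
\|(\bar w_x-u_i)\Psi\|^2\le C/m+C\mathcal E(I_i^+)/\sqrt S .
$$

Use this bound, the inequality $V(u)\ge w_*^2(|u|-w_*)^2/8$, and (9) for $u_{i+1}-u_i$. They show that

$$
\Xi=\sum_i(|u_i|-w_*)^2+\sum_i(u_{i+1}-u_i)^2
$$

has expectation at most $C\mathcal E(I^+)/\sqrt S+Cg/m$.

All these variables commute. Where $\Xi<w_*^2/4$, all $u_i$ have the same sign, so $|u_i-sw_*|\le\sqrt\Xi$. Elsewhere, $|u_i-sw_*|\le\sqrt\Xi+2w_*\le5\sqrt\Xi$. ∎

### C. Local energy inequality

**Proposition 4.** *Let $\Psi$ be as in Lemma 1, and let $I$ be an interval of at most $3\ell$ bonds at the center of $W$. Then*

$$
\mathcal E(I)\le2(\langle H\rangle-E_0)+C\sqrt S/g .
$$

*Proof.* Put $I_0=I$, and obtain $I_{k+1}$ from $I_k$ by adding $3\ell$ bonds at each end. We need only $k\le Cg\log S$, so these intervals stay well inside $W$.

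Fix $k$, and write $J=I_{k+1}$ and $\Lambda=J\setminus I_k$. Divide each component of $\Lambda$ into outer, middle and inner parts of length $\ell$. Let $\vartheta_x$ be $0$ on the outer parts and beyond them. Let it rise linearly across the middle parts, and equal $\pi/2$ on the inner parts and on $I_k$. Put $t_x=\cos\vartheta_x$ and $r_x=\sin\vartheta_x$.

*Trial state.* In the left inner part, choose an even bond $a$ among the first $\xi$ bonds, so that $h_a$ is an integer. Let $s$ be the sign of the average of $w$ over the second block of $\xi$ bonds. If $\lambda\le\lambda_c$, take $s=1$ instead. Apply the controlled unitary

$$
h_x\to s(h_x-h_a),\qquad\phi_x\to s\phi_x\qquad(x<a).
$$

Apply the mirror construction on the right, with its own bond and sign.

Next, adjoin a second copy of $W$ in the state $G_{w_*}$, cut off as in Lemma 1, and denote its fields by primes. Rotate each pair $(w_x-w_*,\,w_x'-w_*)$ through $\vartheta_x$, and treat the second copy as auxiliary. Where $\vartheta_x=\pi/2$, this exchanges the two bonds. Elsewhere both angles start in $[-1,1]$, so they end in $[-2,2]$.

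The new state $\tilde\Psi$ has energy at least $E_0$. On the left, its fields are represented on $\Psi\otimes G_{w_*}$ by

$$
\tilde w_x-w_*=t_x(sw_x-w_*)+r_x(w_x'-w_*),\qquad
\tilde p_x=t_xs(p_x-p_a)+r_xp_x' ,\tag{12}
$$

and likewise on the right. The bonds that determine $s$ and $p_a$ have $t_x=0$. The functions $t,r$ change by $O(1/\ell)$ per bond, and wherever they change, $p_x-p_a$ is a sum of $O(\ell)$ fields $\nu$. Hence $\tilde\Psi$ is tame. Denote its functional by $\tilde{\mathcal E}$.

*Energy difference.* Any shift- and flip-invariant operator located in one of the two regions $\vartheta=0$ has the same expectation in $\Psi$ and $\tilde\Psi$. Expand the terms of $H$ inside $J$, stopping halfway through the outer parts. The unexpanded terms cancel in the energy difference. So do the boundary terms of $H_2$, up to a negligible error. Lemma 2 then gives

$$
E_0-\langle H\rangle_\Psi\le2\tilde{\mathcal E}(J)-\tfrac12\mathcal E(J)+C|J|/m .\tag{13}
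$$

*Gradient terms.* The coefficients of $w_y$ in $B_x$ decay exponentially and sum to zero, as do those of $p_y$. Thus (12) gives

$$
\tilde B_x=t_xsB_x+r_xB_x'+R_x .
$$

The term $B_x'$ acts negligibly on the cut-off Gaussian. The term $R_x$ contains the differences $t_y-t_x$ and $r_y-r_x$. It is negligible unless $x$ is within $m$ of a middle part, where

$$
\|R_x(\Psi\otimes G_{w_*})\|\le\frac C\ell\sum_ye^{-c|x-y|}\bigl(1+\|w_y\Psi\|+\|(p_y-p_a)\Psi\|\bigr).
$$

For $|y-x|\le m$, Lemma 2 gives $\|w_y\Psi\|^2\le CF_y$, and (9) gives $\|(p_y-p_a)\Psi\|^2\le C+C\ell\,\mathcal E(\Lambda)/S$. The other $y$ contribute negligibly. Therefore

$$
S\sum_{x\in J}\|\tilde B_x(\Psi\otimes G_{w_*})\|^2\le C\mathcal E(\Lambda)+CS/\ell .\tag{14}
$$

*Potential terms.* The average of $\tilde w-w_*$ over the $m$ bonds starting at $x$ is

$$
t_x(s\bar w_x-w_*)+r_x(\bar w_x'-w_*)+\rho_x .
$$

Here $\rho_x$ arises from the variation of $t$ and $r$, and has size $O(mS^{5/12}/\ell)$ in every moment. Both $\rho_x$ and $\bar w_x'-w_*$ thus have second and fourth moments $O(1/m)$.

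Where $\vartheta=0$ on the whole block, the expectation of $V$ is unchanged. Where $\vartheta=\pi/2$ on the whole block, it is $O(1/m)$. There remain $O(\ell)$ values of $x$. For these, when $\lambda>\lambda_c$, use

$$
V(w_*+u)\le C(u^2+u^4)\le C'\bigl(V(w_*+u)+u^2\bigr)
$$

and Lemma 3. The new expectation of $V$ is at most

$$
C\bigl[\langle V(\bar w_x)\rangle+\mathcal E(\Lambda)/\sqrt S+g/m\bigr].
$$

When $\lambda\le\lambda_c$, the same bound follows directly, because $V$ is a nonnegative combination of $u^2$ and $u^4$.

Summing, adding (14), and using $g^3\log S\le m$, we obtain

$$
\tilde{\mathcal E}(J)\le Cg\,\mathcal E(\Lambda)+C\sqrt S/g .
$$

*Iteration.* Put $\delta=2(\langle H\rangle-E_0)+C\sqrt S/g$. Then (13) yields

$$
\mathcal E(I_k)\le Cg\bigl[\mathcal E(I_{k+1})-\mathcal E(I_k)\bigr]+\delta .
$$

As in the hole-filling method [15], we rewrite this as

$$
\mathcal E(I_k)-\delta\le\frac{Cg}{1+Cg}\bigl[\mathcal E(I_{k+1})-\delta\bigr].
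$$

Tameness bounds every $\mathcal E(I_k)$ by a fixed power of $S$. After $O(g\log S)$ iterations we have $\mathcal E(I_0)\le\delta+1$. ∎

### D. Domain walls at all length scales

Tile the bulk by blocks of length $\ell$, called level 0. Merge them in pairs to obtain blocks of level $k$ and length $\ell_k=2^k\ell$. For each block, let $Y$ be the average of $S^{-3/2}\kappa_x$ over its *even* bonds. These bonds share no sites, so all the $Y$'s commute.

We first relate $Y$ to the fields. Let $\Psi$ be as in Lemma 1, with $\langle H\rangle-E_0\le\sqrt S$. Proposition 4 gives $F_x\le C\sqrt S$.

By (4), $S^{-3/2}\kappa_x-\sqrt S\sin\phi_x$ is a sum of two terms of the form $U_x^{\pm1}$ times a function bounded by

$$
CS^{-1/2}(1+\nu_x^2+\nu_{x+1}^2).\tag{15}
$$

By Lemma 2(a), it is $O(S^{-1/4})$ on $\Psi$. Also, $\sqrt S\sin\phi_x-w_x=O((|w_x|+|w_x|^3)/S)$ is $o(1)$ on $\Psi$, by (5) and Lemma 2(a). Finally, by (9), the average of $w$ over the even bonds among $x,\dots,x+m-1$ differs from $\bar w_x$ by $o(1)$ on $\Psi$.

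For the rest of this subsection let $\lambda>\lambda_c$. Call two adjacent blocks of equal level *$d$-aligned* if both values of $Y$ lie at distance less than $d$ from the same one of $\pm w_*$. Let $\tau_k(d)$ be the infimum of $\langle H\rangle-E_0$ over spin states in which some specified adjacent level-$k$ pair fails to be $d$-aligned with probability one.

**Lemma 5.** *For fixed $0<d\le w_*/4$ and large $S$, we have $\tau_0(d)\ge cd^2\sqrt S$.*

*Proof.* Let $\Pi$ project onto $H-E_0\le\epsilon\sqrt S$, with $\epsilon\le1$. Take a unit vector in its range and form $\Psi$.

For an adjacent pair of blocks, let $\mathbf y=(y_1,y_2)$ be the even-bond averages of $\sqrt S\sin\phi_x$, and write $\mathbf Y=(Y_1,Y_2)$. The preceding estimates, Lemma 3 and Proposition 4 give

$$
\|(y_i-sw_*)\Psi\|^2\le C\epsilon+o(1),
$$

with a common sign $s$.

Choose a smooth $f:\mathbb R^2\to[0,1]$ that vanishes on the $d/2$-aligned set and equals one off the $d$-aligned set. Then $\|f(\mathbf y)\Psi\|\le C\sqrt\epsilon/d+o(1)$.

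To replace $\mathbf y$ by $\mathbf Y$, use Duhamel's formula:

$$
\|(e^{i\zeta\cdot\mathbf Y}-e^{i\zeta\cdot\mathbf y})\Psi\|
\le\sup_{0\le\theta\le1}\|\zeta\cdot(\mathbf Y-\mathbf y)e^{i\theta\zeta\cdot\mathbf y}\Psi\|
\le C(1+|\zeta|)^3S^{-1/4}.
$$

The last step follows from (15). Conjugation by $e^{i\theta\zeta\cdot\mathbf y}$ changes $\nu_x$ by a function of $\phi$ which, together with its derivatives, is $O(|\zeta|)$.

The Fourier transform of $1-f$ decays rapidly, so

$$
\|f(\mathbf Y)\Pi\|\le C\sqrt\epsilon/d+o(1)\le\tfrac12
$$

when $\epsilon$ is a small multiple of $d^2$. A state that is certainly not $d$-aligned satisfies $f(\mathbf Y)\psi=\psi$, and hence $\|\Pi\psi\|\le1/2$. Its energy is therefore at least $E_0+\frac34\epsilon\sqrt S$. ∎

**Proposition 6.** *Fix $0<d\le w_*/4$. For large $S$, in any ground state, an adjacent level-$k$ pair fails to be $3d$-aligned with probability at most $C_d\sqrt S/\ell_k$.*

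*Proof.* We use the IMS localization identity [16]. For self-adjoint $\chi_\alpha$ with $\sum_\alpha\chi_\alpha^2=1$, it reads

$$
H=\sum_\alpha\chi_\alpha H\chi_\alpha+\tfrac12\sum_\alpha[\chi_\alpha,[\chi_\alpha,H]] .
$$

Given $d'$ and $\eta$ with $d'+\eta<w_*$, choose smooth functions with $\chi_+^2+\chi_-^2+\chi_0^2=1$. Require $\chi_\pm(u)=1$ for $|u\mp w_*|\le d'$, and $\chi_\pm(u)=0$ for $|u\mp w_*|\ge d'+\eta/2$.

The double commutator $[\kappa_x,[\kappa_y,H]]$ is $O(S^4)$ and vanishes unless $|x-y|\le C$. Hence $\|[Y,[Y,H]]\|\le CS/\ell_k$ for a block of level $k$. Fourier transformation gives

$$
\|[\chi_\alpha(Y),[\chi_\alpha(Y),H]]\|\le\|\widehat{\chi_\alpha'}\|_1^2\,\|[Y,[Y,H]]\|\le\frac{CS}{\eta^2\ell_k}.\tag{16}
$$

Take a state in which a level-$(k+1)$ pair is certainly not $(d'+\eta)$-aligned. Localize its four level-$k$ blocks one after another.

The pieces labeled $++++$ and $----$ vanish, since averaging would make the original pair aligned. Every other piece has a label $0$ or two adjacent opposite labels. In such a piece, some level-$k$ pair is certainly not $d'$-aligned. Therefore

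$$
\tau_{k+1}(d'+\eta)\ge\tau_k(d')-\frac{CS}{\eta^2\ell_k}.\tag{17}
$$

Iterate from $d'=d$, with $\eta=(d/8)2^{-k/4}$ at step $k$. These increments sum to less than $d$, and the energy losses sum to at most $CS/(d^2\ell)$. Lemma 5 gives, for every $k$ and large $S$,

$$
\tau_k(2d)\ge cd^2\sqrt S-\frac{C\sqrt S}{d^2g}\ge\tfrac12cd^2\sqrt S .\tag{18}
$$

Finally, localize a ground state on a level-$k$ pair, with $d'=2d$ and $\eta=d$. All pieces other than $++$ and $--$ have excitation energy at least $\tau_k(2d)$. By (16), their total weight is at most $CS/[d^2\ell_k\tau_k(2d)]$. This weight bounds the probability in question. ∎

### E. Chiral correlation function

Let $\Phi$ be a ground state, and let $Y(x)$ belong to the level-0 block containing $x$. Let $\Psi$ be the cutoff of $\Phi$ in a window around $x$. Proposition 4 gives $\mathcal E(I^+)\le C\sqrt S/g$ for this block $I$. It follows that

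$$
\|(\bar w_z-sw_*)\Psi\|=o(1)\qquad(z\in I).
$$

For $\lambda>\lambda_c$, this is Lemma 3. For $\lambda\le\lambda_c$, we have $V(u)\ge u^4/8$. Each block of $\xi$ bonds then contains a $z$ with $\langle\bar w_z^4\rangle=O(1/g)$, and (9) extends the smallness of $\|\bar w_z\Psi\|$ to the whole block.

Write $w_x-\bar w_x=D+D^\dagger$. By (10), $\|D\Psi\|=o(1)$ and $\|D^\dagger\Psi\|=O(1)$. The estimates at the start of Sec. III D now give

$$
\|Y(x)\Phi\|=w_*+o(1),\qquad
S^{-3/2}\kappa_x\Phi=Y(x)\Phi+D^\dagger\Psi+o(1).\tag{19}
$$

If $|x-y|\ge S$, the windows around $x$ and $y$ are disjoint. For $Z=Y(y)$ or $Z=S^{-3/2}\kappa_y$, the operator $D$ commutes with $Z$. Thus $\langle D^\dagger\Psi,Z\Psi\rangle=\langle Z\Psi,D\Psi\rangle=o(1)$. Using (19) at both points, we find

$$
S\,C_\kappa(x,y)=\langle Y(x)Y(y)\rangle+o(1).\tag{20}
$$

For $\lambda\le\lambda_c$, (19) and (20) prove the theorem.

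For $\lambda>\lambda_c$, choose a top level $k_*$ with $L^{2/3}\le\ell_{k_*}<2L^{2/3}$. Consider the following pairs:

- At each level $k<k_*$, the two halves of the level-$(k+1)$ block containing $x$, and likewise for $y$.
- All adjacent pairs of level $k_*$.

By Proposition 6, the probability that any of them fails to be $3d$-aligned is at most

$$
C_d\bigl(g^{-1}+\sqrt S\,L^{-1/3}\bigr).
$$

This tends to zero when $L\to\infty$ and then $S\to\infty$. If none fails, the sign is passed from each block to its parent and across the top level. So $Y(x)$ and $Y(y)$ lie within $3d$ of the same one of $\pm w_*$.

Since $\langle Y(x)^2\rangle=w_*^2+o(1)$, the exceptional event contributes at most $Cd+o(1)$ to this second moment, and similarly for $y$. The Cauchy–Schwarz inequality gives

$$
|\langle Y(x)Y(y)\rangle-w_*^2|\le Cd+o(1).
$$

Letting $d\to0$ in this bound and using (20) completes the proof. The constants depend on $\lambda$ only through an upper bound on $|\lambda|$ and, when $\lambda>\lambda_c$, a lower bound on $w_*$. This gives the stated uniformity. ∎

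## IV. $S$-dependence

The theorem identifies the onset of chirality at the scale $C_\kappa\sim1/S$:

$$
j_c=\frac14+\frac{\lambda_c(\Delta)}S+o(1/S),\qquad\lambda_c(0)=\frac{\sqrt6}{16}.\tag{21}
$$

The coefficient tends to $1/4$ as $\Delta\to1$, although the theorem excludes $\Delta=1$ itself. Above the onset, $C_\kappa\simeq8(j-j_c)$, which is the classical law with a displaced threshold. Equation (18) shows that a domain wall there costs at least a constant times $\sqrt S$, however widely it is spread.

Table I compares (21) with the published $XY$ data. The theorem makes no claim at these small spins, but the leading term is already within 4% of the numerical value for $S=3/2$ and $2$.

**Table I.** Onset of chiral order for $\Delta=0$. The last two rows are evaluations of closed formulas.

| $S$ | $1/2$ | $1$ | $3/2$ | $2$ |
|---|---|---|---|---|
| Numerical value [3] | 1.26 | 0.473 | 0.339 | 0.318 |
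| $1/4+\sqrt6/(16S)$ | 0.556 | 0.403 | 0.352 | 0.327 |
| Integer-spin estimate [5] | – | 0.321 | – | 0.268 |

The theorem corrects the picture behind (2). That theory has the classical pitch once $j-1/4\gg S^{-2}$, and so would give $SC_\kappa\to8\lambda$ for every $\lambda>0$. The true limit is zero for $0<\lambda\le\lambda_c$. The difference comes from fluctuations at the lattice scale: the integral (3) receives contributions from the whole Brillouin zone.

The result also bears on the overshoot reported in Ref. [3]. At large $S$, chirality is suppressed over an interval of width $\lambda_c/S$ beyond the classical threshold. A nonchiral phase extending from small $j$ must nevertheless end by $1/4+(\lambda_c+o(1))/S$. Any overshoot of the spin-fluid boundary therefore vanishes at least as fast as $1/S$, as the conjectured turning back requires.

## V. Summary

We have proved chiral long-range order in the frustrated easy-plane chain at $j=1/4+\lambda/S$, for $\lambda>\lambda_c(\Delta)$ and all sufficiently large $S$. We have also obtained the limiting order parameter for every $\lambda$. The threshold and amplitude are the same for integer and half-odd-integer spins. The proof assumes no spectral gap, reflection positivity or sign structure of the wavefunction.

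Three questions remain. For $\lambda\le\lambda_c$, we show that the chiral correlation is $o(1/S)$, not that it vanishes exactly at finite $S$. We do not decide whether the ordered state is gapless, nor resolve the narrow gapped chiral phase of Ref. [3]. Finally, the constants are not optimized, and we give no explicit smallest spin.
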